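\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{mathptmx}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\cP{{\mathcal P}}
\def\cB{{\mathcal B}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\relint}{relint}

\begin{document}

\title[Unimodular triangulation by vectors of bounded length]{Unimodular triangulation of cones by vectors whose length is bounded in terms of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Von Thaden proved that a simplicial $d$-cone of multiplicity $\mu$ has a unimodular triangulation by vectors of length at most $\mu^{O(d)}$. We show that the multiplicity can be removed from the bound altogether: vectors of length at most $d^{(10d^5)^{d+1}}$ suffice for every $d$-cone. As a consequence, for each $d$ there is one dilatation factor that gives every lattice $d$-polytope a unimodular triangulation.
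\end{abstract}

\maketitle

\section{Introduction}

A unimodular triangulation of a rational cone $C\subset\RR^d$ is the combinatorial form of a resolution of the associated toric singularity. One always exists, but the classical construction by repeated stellar subdivision may introduce very long vectors. The natural unit of length is the polytope $\Delta_C$, the convex hull of the origin and the extreme integral generators of $C$. One asks for a number $c$ such that $C$ has a unimodular triangulation with all its vectors in $c\Delta_C$.

For $d=3$ one can take $c=2$, by a theorem of Seb\H{o} \cite{Se90}. In higher dimension, the bounds known to us all grow with the multiplicity $\mu$ of the simplicial cone $C$. That of Bruns and Gubeladze \cite[Theorem 4.1]{BG02} is exponential in $\mu$. Bruns and von Thaden \cite{BvT17} lowered it to $d^2\mu^{O(\log\mu)}$, and von Thaden \cite{vT19} reached $\mu^{O(d)}$. A bound independent of $\mu$ was available for unimodular \emph{covers} \cite[Theorem 1.3]{BG02}. We prove that there is one for triangulations as well: by Theorem \ref{main},
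$$
c=d^{(10d^5)^{d+1}}
$$
works for every $d$-cone, simplicial or not. In geometric terms, every $\mathbb Q$-factorial affine toric variety has a toric resolution whose exceptional divisors have log discrepancies bounded in terms of the dimension alone.

The result carries over to polytopes. By the Knudsen--Mumford--Waterman theorem \cite[Chapter III]{KKMS}, every lattice polytope $P$ has a multiple with a unimodular triangulation. Haase, Paffenholz, Piechnik and Santos \cite{HPPS} bounded the factor in terms of the dimension and the volume of $P$, and Liu \cite{Li21} showed that all factors beyond a threshold depending on $P$ work. In dimension $3$ the factor $4$ works for all $P$, by Kantor and Sarkaria \cite{KS03}. Whether such a common factor exists in every dimension is recorded as an open question in \cite{SZ13} and \cite{Li21}. Corollary \ref{polytopes} answers it affirmatively.

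Instead of decreasing the multiplicity, our proof increases the number of independent integral linear forms that are small on a cone. This number can go up only $d$ times. A model is the three-dimensional work of Kantor and Sarkaria \cite{KS03} and of Santos and Ziegler \cite{SZ13}, where tetrahedra of width one in two directions play a special role and the obstacle is the crossing of two lattice paths. We also borrow three known devices. Pulling back a triangulation along a projection comes from semistable reduction \cite{AK00}. Lifting lattice points by a square is Delaunay's construction. The cyclic sign rule in Section \ref{aux} is the negative cycle familiar from Boolean networks; compare the pseudo unique sink orientations of \cite{BoG17}.

We do not determine the growth of the best constant in $d$. Ours is doubly exponential, whereas the known lower bound is $d-1$ (see \cite[Remark 1.4(f)]{BG02}), and for small $\mu$ the earlier bounds remain numerically better. We also do not claim that our triangulations are regular. For standard terminology we refer to \cite{BG09} and \cite{DRS10}.

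\section{Auxiliary results}\label{aux}

Throughout, $d\ge2$, the lattice is $\ZZ^d$, and cones are rational, polyhedral and pointed. The cone $C\subset\RR^d$ has dimension $d$, and a \emph{triangulation} of $C$ is a simplicial fan with support $C$.

A \emph{marked cone} is a simplicial cone $D$ with a non-zero lattice vector chosen on each extreme ray. These vectors $v_1,\dots,v_n$ are its \emph{generators}. If no marking is specified, they are the primitive ones. For $x=\sum x_iv_i\in\lin D$ we call the $x_i$ the coordinates of $x$ and put
$$
\|x\|_D=|x_1|+\dots+|x_n|.
$$

\begin{definition}
A marked $d$-cone is \emph{$(k,w)$-flat} if there are linearly independent integral linear forms $u_1,\dots,u_k$ on $\RR^d$ with $|u_i(v)|\le w$ for all $i$ and all generators $v$.
\end{definition}

Let $D'\subset D$ be marked $d$-cones such that the generators of $D'$ have $D$-norm at most $H$. Then $\|x\|_D\le H\|x\|_{D'}$ for all $x$, and
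\begin{equation}\label{inherit}
D\text{ is $(k,w)$-flat}\quad\Longrightarrow\quad D'\text{ is $(k,wH)$-flat}.
\end{equation}
Flatness is detected by the absence of short lattice vectors.

\begin{lemma}\label{transfer}
Let $D$ be a marked $d$-cone, $1\le r\le d$ and $\delta>0$. If there are no $r$ linearly independent lattice vectors of $D$-norm less than $\delta$, then $D$ is $(d-r+1,(d!)^2/\delta)$-flat.
\end{lemma}

\begin{proof}
By Mahler's transference theorem \cite{Ma39}, the successive minima $\lambda_i$ of $\ZZ^d$ for a norm and the successive minima $\lambda_i^*$ of the dual lattice for the dual norm satisfy $\lambda_r\lambda^*_{d-r+1}\le(d!)^2$. Here $\lambda_r\ge\delta$, and the dual norm of $u$ is $\max_i|u(v_i)|$.
\end{proof}

\begin{lemma}\label{hollow}
Let $A$ be an affine subspace of dimension $r\ge1$ containing a lattice point. Let $R\subset A$ be a convex set whose interior in $A$ contains no lattice point. If $0<\delta<1/r$, then $\delta(R-R)$ does not contain $r$ linearly independent lattice vectors.
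\end{lemma}

\begin{proof}
Suppose $n_1,\dots,n_r$ are such vectors. Then $R$ contains a translate of each segment $[0,1/\delta]\,n_j$ and, by averaging, a translate of $\sum_j[0,1/(r\delta)]\,n_j$. Since $1/(r\delta)>1$, the interior of this parallelotope meets every coset of $\sum_j\ZZ n_j$ in $A$. So it contains a lattice point.
\end{proof}

Our aim is to subdivide a cone so that a subspace $V$ spanned by short lattice vectors is no longer spanned by vectors that are short for the new cones. We first do this when $V$ is in a special position.

\begin{definition}
Let $V\ne0$ be a subspace of $\RR^d$. A marked cone $E$ is \emph{$V$-Cayley} if its generators can be partitioned into sets $J_0,J_1,\dots,J_s$, with $s\ge0$, $J_0$ possibly empty and $|J_i|\ge2$ for $i\ge1$, such that
$$
V=\{x\in\lin E: a_1(x)=\dots=a_s(x)=0\}.
$$
Here $a_i(x)$ is the sum of the coordinates of $x$ at the generators in $J_i$.
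\end{definition}

We will use the following standard construction \cite[Chapters 2 and 4]{DRS10}. Let $A$ be a finite, totally ordered set of non-zero vectors, no two on the same ray, which generates a pointed cone. Given $\omega:A\to\RR$, take the regular subdivision of $\cone(A)$ with heights $\omega$ and refine it by pulling in the given order. The result is a triangulation of $\cone(A)$ with generators in $A$, and it has two properties.
\begin{itemize}
\item[(R1)] For each cone $G$ of maximal dimension there is a linear form $\ell$ with $\ell\le\omega$ on $A$ and $\ell=\omega$ on the generators of $G$.
\item[(R2)] On each face of $\cone(A)$ it induces the triangulation obtained in the same way from the elements of $A$ in that face.
\end{itemize}

The idea is to lift the lattice points of a slice of $E$ parallel to $V$ by the square of a linear form. This form must be non-constant on the slice, and it must vanish on all generators of $E$ to which the slice is joined. No single form does both. We therefore cut the slice into $2^s$ parts, in such a way that each part avoids a portion of some $J_i$.

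\begin{theorem}\label{cayley}
Let $E$ be $V$-Cayley and $r=\dim V$. There is a finite set $\cP_E$ of marked cones in $E$, with pairwise disjoint relative interiors, such that:
\begin{enumerate}
\item the union $W_E$ of their relative interiors is an open and dense subset of $\relint E$;
\item their generators have $E$-norm at most $d$;
\item a face of a member of $\cP_E$ either belongs to $\cP_E$, with the inherited marking, or it is disjoint from $W_E$ and its generators are non-negative integral combinations of those of $E$;
\item if $G\in\cP_E$ and $\dim G=\dim E$, then $V$ does not contain $r$ linearly independent lattice vectors of $G$-norm less than $1/r$.
\end{enumerate}
\end{theorem}

\begin{proof}
First let $s=0$, so that $V=\lin E$. Let $X$ consist of $J_0$ and the lattice points of $\relint E$ of $E$-norm at most $1$. Triangulate the complex of bounded faces of $\conv(X)+E$ without new vertices. The cones over the simplices, marked by the vertices, triangulate $E$. Let $\cP_E$ consist of those that meet $\relint E$. Then (1)--(3) are clear. For $G$ as in (4) there is a linear form $\ell$ with $\ell\ge1$ on $X$ and $\ell=1$ on the generators of $G$. Let $R$ be the convex hull of $0$ and these generators. A lattice point in the relative interior of $R$ would belong to $X$ and satisfy $\ell<1$, so there is none. Every $n\in V$ lies in $\|n\|_G(R-R)$, and (4) follows from Lemma \ref{hollow}.

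Now let $s\ge1$. Split each $J_i$, $i\ge1$, into non-empty sets $J_i^+$ and $J_i^-$. Let $y_i^+$ and $y_i^-$ be the corresponding sums of coordinates, so that $a_i=y_i^++y_i^-$, and put
$$
t=\tfrac12\min(a_1,\dots,a_s).
$$

\emph{Step 1: the regions.} For a sign vector $\eps\in\{+,-\}^s$ put $\eps_{s+1}=-\eps_1$. Call $i\in\{1,\dots,s\}$ \emph{free} if $\eps_i=\eps_{i+1}$, and \emph{blocked} otherwise. Because $\eps_{s+1}\ne\eps_1$, at least one index is blocked. Let $W_\eps$ be the open set of all $x\in\relint E$ with
\begin{equation}\label{region}
y_i^{\eps_i}(x)>t(x)\ \text{ for free } i,\qquad y_i^{-\eps_i}(x)<t(x)\ \text{ for blocked } i.
\end{equation}

Consider a point $x\in\relint E$ at which all $y_i^\pm$ differ from $t$. For each $i$, at least one of $y_i^+,y_i^-$ exceeds $t$. If exactly one does, the $i$th condition in \eqref{region} says that $\eps_i$ is its sign. If both do, the condition says that $\eps_i=\eps_{i+1}$. The first case occurs for an index $m$ with $a_m=2t$. So the conditions determine $\eps_m$, and then successively $\eps_{m-1},\dots,\eps_1,\eps_s,\dots,\eps_{m+1}$, each condition being used once. Thus $x$ lies in exactly one $W_\eps$. Such points are dense in $E$. Hence the open sets $W_\eps$ are pairwise disjoint and their union is dense in $E$.

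\emph{Step 2: the shape of a region.} Fix $\eps$. Let $K$ be the set of points of $E$ satisfying the weak form of the inequalities \eqref{region}. For a proper subset $S$ of $\{1,\dots,s\}$ put
$$
K_S=\{x\in K: a_i(x)=2t(x)\text{ for all } i\notin S\}.
$$
If $m\notin S$, then $K_S$ is given by $a_i\ge a_m$ for $i\in S$, by $a_i=a_m$ for $i\notin S$, and by the inequalities of $K$ with $a_m/2$ in place of $t$. So $K_S$ is a convex cone on which $t$ is linear. These cones cover $K$, and $K_S\cap K_{S'}=K_{S\cap S'}$ is a face of both $K_S$ and $K_{S'}$. Put
\begin{equation}\label{slice}
\begin{aligned}
Q&=\{x\in E: a_i(x)=2,\ y_i^{\eps_i}(x)\ge1\text{ for } i=1,\dots,s\}\\
&=\sum_{i=1}^s\bigl(\conv J_i+\conv J_i^{\eps_i}\bigr)+\cone(J_0).
\end{aligned}
\end{equation}
The affine hull of $Q$ is a translate of $V$ and contains lattice points. Moreover $\relint Q\subset W_\eps$. Let
$$
T_i=J_i\ \text{ for free } i,\qquad T_i=J_i^{\eps_i}\ \text{ for blocked } i.
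$$
We claim that $K_S$ is generated by $Q$, $J_0$ and the $T_i$ with $i\in S$. All these vectors lie in $K_S$. Conversely, let $x\in K_S$ and $t=t(x)$. For each $i\in S$ we lower coordinates of $x$ at $T_i$, keeping them non-negative, until $a_i=2t$. This can be done so that $y_i^{\eps_i}\ge t$ at the end. For blocked $i$ this is because $y_i^{-\eps_i}\le t$, and for free $i$ we lower the coordinates at $J_i^{-\eps_i}$ first. What remains lies in $tQ$ if $t>0$, and in $\cone(J_0)$ if $t=0$. This proves the claim.

\emph{Step 3: the triangulation of a region.} Choose a blocked index $j$ and put $\varphi=y_j^{-\eps_j}$. This linear form vanishes on $J_0$ and on all $T_i$, but not on $V$.

Let $X\subset Q$ be the finite set consisting of the sums $\sum_{i=1}^s(g_i+g_i')$ with $g_i\in J_i$ and $g_i'\in J_i^{\eps_i}$, together with the lattice points of $\relint Q$ whose coordinates at $J_0$ are at most $1$. By Step 2, $K_S$ is generated by
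$$
A_S=X\cup J_0\cup\bigcup_{i\in S}T_i.
$$
Set $\omega=\varphi^2$ on $X$, and $\omega=0$ on $J_0$ and the $T_i$. Fix a total order on all these vectors, and triangulate each $K_S$ using $A_S$ and $\omega$. For $S'\subset S$ we have $A_S\cap K_{S'}=A_{S'}$. So by (R2) the triangulations fit together to a simplicial fan $\Theta_\eps$ with support $K$. We mark its cones by the vectors of the $A_S$.

The set $K_S\setminus W_\eps$ is a union of faces of $K_S$. Hence a cone of $\Theta_\eps$ either has its relative interior in $W_\eps$ or is disjoint from $W_\eps$. Let $\cP_E$ consist of the cones of the first kind, for all $\eps$. Then (1) holds by Step 1, and (2) holds because the points of $X$ have $E$-norm at most $2s+|J_0|\le d$.

A cone of the second kind has no generator in $\relint Q$, so its generators are non-negative integral combinations of those of $E$. Since each $K_S$ contains $\relint Q$, the set $K$ lies in the closure of $W_\eps$, and therefore misses the other open sets $W_{\eps'}$. This proves (3).

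\emph{Step 4: proof of \textup{(4)}.} Let $G\in\Theta_\eps$ have the dimension of $E$, say $G\subset K_S$, and take $\ell$ as in (R1). The generators of $G$ form sets $X'\subset X$, $Z_0\subset J_0$ and $Z_i\subset T_i$ for $i\in S$. Here $X'\neq\emptyset$, since $t$ does not vanish on $G$. Consider the convex set
$$
R=\{x\in Q:\varphi(x)^2\le\ell(x)\}.
$$

Suppose that $x$ is a lattice point in the interior of $R$, taken in the affine hull of $Q$. Then $x\in\relint Q$. Also $\varphi(x)^2<\ell(x)$, because $\varphi^2-\ell$ is strictly convex in some direction of $V$ and is non-positive near $x$. Subtract elements of $J_0$ from $x$ until its coordinates at $J_0$ lie in $(0,1]$. This gives a point $x'\in X$. As $\varphi=0$ and $\ell\le0$ on $J_0$, we obtain
$$
\omega(x')=\varphi(x)^2<\ell(x)\le\ell(x'),
$$
contradicting (R1). So $R$ satisfies the hypothesis of Lemma \ref{hollow}.

By (R1) we have $X'\subset R$. Fix $x\in X'$. For $z\in Z_0$ we have $\varphi(z)=\ell(z)=0$, hence $x+z\in R$ and $\pm z\in R-R$. Next let $i\in S$. The simplex $\conv T_i$ is one of the summands in \eqref{slice}. So $x=x^\circ+p$ with $p\in\conv T_i$ and $x^\circ+\conv T_i\subset Q$. For $z\in Z_i$ we have $\varphi(z)=\varphi(p)=0$ and $\ell(z)=0\ge\ell(p)$, hence $x^\circ+z\in R$. Thus $R$ contains a translate of $Z_i$.

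Finally, write $n\in V$ as a linear combination of the generators of $G$, and choose $m\notin S$. From $a_m(n)=0$ we see that the coefficients at $X'$ sum to zero. Then $a_i(n)=0$ shows that the coefficients at $Z_i$ sum to zero for each $i\in S$. A combination of points of $R$ whose coefficients have sum zero and absolute sum $\rho$ lies in $(\rho/2)(R-R)$. As $R-R$ is convex and contains $0$, it follows that $n\in\|n\|_G(R-R)$. Now Lemma \ref{hollow} gives (4).
\end{proof}

The cones of Theorem \ref{cayley} need not meet face to face. However, they can fail to do so only along faces whose generators are small integral combinations of the old ones. The next two lemmas show that such defects can be repaired at a bounded cost.

Let $\Sigma$ be a triangulation of $C$. The \emph{length} of $x\in D\in\Sigma$ is $|x|_\Sigma=\|x\|_D$, and $x$ is \emph{$\Sigma$-integral} if its coordinates in $D$ are integers. Neither notion depends on the choice of $D$. A simplicial refinement $\Sigma'$ has \emph{length at most $H$ over $\Sigma$} if its primitive generators have length at most $H$. In that case $|x|_\Sigma\le H|x|_{\Sigma'}$, so lengths multiply under successive refinements.

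An \emph{$M$-form} on $D\in\Sigma$ is a linear form on $\lin D$ whose values on the generators are integers in $[-M,M]$. An \emph{$M$-cell} is a maximal subset of some $\relint D$ on which every $M$-form on $D$ has constant sign ($+$, $-$ or $0$). The $M$-forms on a face of $D$ are exactly the restrictions of those on $D$. So for $M\geq1$ the $M$-cells are the relative interiors of the cones of a fan refining $\Sigma$.

\begin{lemma}\label{cells}
Let $M\ge d$ be an integer.
\begin{enumerate}
\item Every non-zero $M$-cell contains a $\Sigma$-integral vector of length at most $M^{2d}$.
\item If $H\geq1$ and $H^{d-1}\le M$, then a subcone of $D\in\Sigma$ generated by linearly independent $\Sigma$-integral vectors of length at most $H$ is a union of $M$-cells.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each extreme ray of the closed cell spans a line cut out by $M$-forms. By Cramer's rule it contains a non-zero $\Sigma$-integral vector of length at most $d!\,M^{d-1}$. The sum of a maximal linearly independent set of these vectors lies in the cell. Its length is at most $d\cdot d!\,M^{d-1}\le M^{2d}$.

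(2) Complete the vectors to a basis of $\lin D$ by generators of $D$. In the coordinates of $D$, this basis is an integral matrix whose columns have $\ell^1$-norm at most $H$. Its cofactors have absolute value at most $H^{d-1}$. So the forms of the dual basis are multiples of $M$-forms, and the subcone is given by sign conditions on them.
\end{proof}

\begin{lemma}\label{glue}
Let $H\ge d$ be an integer. Let $\cP$ be a finite set of non-zero marked cones, called pieces, with pairwise disjoint relative interiors, and let $U$ be the union of these relative interiors. Suppose that:
\begin{enumerate}
\item each piece lies in a cone of $\Sigma$, and its generators have length at most $H$;
\item $U$ is open in $C$;
\item a face of a piece either is a piece, with the inherited marking, or it is disjoint from $U$ and has $\Sigma$-integral generators.
\end{enumerate}
Then $\Sigma$ has a simplicial refinement $\Sigma'$ of length at most $H'=H^{2d(d-1)}$ with the following property. Every $d$-cone of $\Sigma'$ that meets $U$ lies in a piece $G$, and its generators have $G$-norm at most $H'$.
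\end{lemma}

\begin{proof}
Put $M=H^{d-1}$, so that $H'=M^{2d}$. Let $Y$ be the union of those faces of pieces that are not pieces. By (3) and Lemma \ref{cells}(2), $Y$ is a union of $M$-cells and is disjoint from $U$. The closure of $U$ is $U\cup Y$. An $M$-cell meeting $U$ misses $Y$, so its intersection with $U$ is both open and closed in the cell. Hence the cell lies in $U$.

Consequently $C$ is partitioned into the relative interiors of the pieces and the $M$-cells disjoint from $U$. Call these sets \emph{strata}. The relative boundary $\partial\sigma$ of a stratum $\sigma$ is a union of strata. For a piece this follows from (3) and the description of $Y$, and for an $M$-cell it follows from (2).

Choose a lattice point $b_\sigma$ in each non-zero stratum $\sigma$: the sum of the generators for a piece, and a vector as in Lemma \ref{cells}(1) for an $M$-cell. All $b_\sigma$ have length at most $H'$. Let $\Sigma'$ consist of $\{0\}$ and the cones
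$$
\cone(b_{\sigma_1},\dots,b_{\sigma_m}),\qquad \sigma_i\subset\partial\sigma_{i+1}\ \text{ for } i<m.
$$
These cones are simplicial, because the closure of $\sigma_i$ lies in a proper face of the closure of $\sigma_{i+1}$. Every point of $\sigma$ is uniquely of the form $\alpha b_\sigma+y$ with $\alpha>0$ and $y\in\partial\sigma$. By induction on the dimension, the relative interiors of the cones with $\sigma_m=\sigma$ therefore partition $\sigma$. As $\Sigma'$ is closed under taking faces, it is a triangulation of $C$ refining $\Sigma$.

If a $d$-cone of $\Sigma'$ meets $U$, then by (2) its last stratum is the interior of a piece $G$. Let $\sigma$ be one of its strata. If $\sigma$ comes from a piece, this piece is a face of $G$, and $\|b_\sigma\|_G\le d$. Otherwise $b_\sigma$ lies in a face of $G$ with $\Sigma$-integral generators. These have length at least $1$, so $\|b_\sigma\|_G\le|b_\sigma|_\Sigma\le H'$. Passing to primitive vectors preserves all these bounds.
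\end{proof}

The triangulations produced on the way to a unimodular one will be of the following kind.

\begin{definition}
A \emph{$(k,w)$-triangulation} of $C$ is a triangulation all of whose $d$-cones are $(k,w)$-flat.
\end{definition}

\section{The algorithm}\label{algo}

Fix a $(k,w)$-triangulation $\Sigma$ of $C$, where $0\le k<d$ and $w\ge d$ is an integer, and put $r=d-k$. We will refine $\Sigma$ so as to gain one more linear form on each $d$-cone. Call $D\in\Sigma$ \emph{crowded} if $\lin D$ contains $r$ linearly independent lattice vectors of $D$-norm less than $1/w$. By Lemma \ref{transfer}, only the crowded cones need attention.

\begin{lemma}\label{crowded}
If $D$ is crowded, then the lattice vectors in $\lin D$ of $D$-norm less than $1/w$ span a space $V_D$ of dimension exactly $r$. Moreover, $D$ has a unique minimal crowded face $F$, and $V_F=V_D$.
\end{lemma}

\begin{proof}
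Take a $d$-cone of $\Sigma$ containing $D$, with forms $u_1,\dots,u_k$ witnessing its flatness. A lattice vector $n$ with $\|n\|_D<1/w$ has $|u_i(n)|<1$, hence $u_i(n)=0$. So $V_D$ is the common kernel of the $u_i$. A face of $D$ is crowded if and only if its linear hull contains $V_D$. The smallest such face is spanned by the generators whose coordinate does not vanish identically on $V_D$.
\end{proof}

Given a triangulation of a minimal crowded cone $F$, we call a cone $E$ of it a \emph{core} if $V_F\subset\lin E$ and no proper face of $E$ has this property. As in the last proof, every cone whose linear hull contains $V_F$ has exactly one core among its faces.

\begin{lemma}\label{reduce}
Every minimal crowded cone $F$ has a triangulation such that:
\begin{enumerate}
\item each ray contains a non-zero $\Sigma$-integral vector of length at most $w^{4d^2}$;
\item each core becomes $V_F$-Cayley when marked by suitable $\Sigma$-integral vectors of length at most $w^{4d^3+d-1}$.
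\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_n$ be the generators of $F$, and put $e=n-r$. If $e=0$, take $F$ and its faces. Otherwise, $e$ of the forms $u_i$ from the last proof define a surjection $\pi:\lin F\to\RR^e$ with kernel $V_F$. The $\pi(v_j)$ are integral vectors with entries in $[-w,w]$.

The hyperplanes spanned by subsets of the $\pi(v_j)$ cut $\RR^e$ into a complete fan. Triangulate it without new rays, and call the result $\cB$. For each face $F'$ of $F$, the image $\pi(F')$ is a union of cones of $\cB$. Indeed, by Carath\'eodory's theorem it is covered by cones over linearly independent subsets of the $\pi(v_j)$, and each such subset extends to a basis of the same kind. The cones $F'\cap\pi^{-1}(\beta)$, $\beta\in\cB$, form a fan with support $F$. We triangulate this fan without new rays.

Let $\rho$ be one of its rays. Take $F'$ and $\beta$ minimal with $\rho\subset F'$ and $\pi(\rho)\subset\beta$, so that $\rho=F'\cap\pi^{-1}(\beta)$. Since $\pi(F')$ meets $\relint\beta$, it contains $\beta$. Hence $\pi(\rho)=\beta$, and $\beta$ is $\{0\}$ or a ray of $\cB$. The line $\lin\rho=\lin F'\cap\pi^{-1}(\lin\beta)$ is therefore cut out by coordinates and by forms
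$$
x\longmapsto\det\bigl(\pi(v_{j_1}),\dots,\pi(v_{j_{e-1}}),\pi(x)\bigr).
$$
These are $M$-forms for $M=w^{2d}\ge e!\,w^e$. So $\rho\setminus\{0\}$ is an $M$-cell, and Lemma \ref{cells}(1) gives (1).

Mark a core $E$ by the vectors from (1). It maps into a cone of $\cB$, and each generator maps to $0$ or into a ray of that cone. Let $J_0$ consist of the generators mapping to $0$, and group the others into $J_1,\dots,J_s$ according to their image rays. For $g\in J_i$, $i\geq1$, write $\pi(g)=m_gp_i$ with $p_i\in\ZZ^e$ primitive. Then $1\le m_g\le w^{4d^2+1}$. Multiply $g$ by the product of the $m_{g'}$ with $g'\in J_i\setminus\{g\}$. The new length is at most
$$
w^{4d^2+(d-1)(4d^2+1)}=w^{4d^3+d-1}.
$$
Now all elements of $J_i$ have the same image, and the $s$ images are linearly independent. So $V_F$ is given in $\lin E$ by $a_1=\dots=a_s=0$. Finally, $|J_i|\ge2$ for $i\ge1$, since otherwise $V_F$ would lie in the linear hull of a facet of $E$.
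\end{proof}

Recall that the \emph{link} of a cone $F$ in a simplicial fan consists of the cones $L$ of the fan for which $L\cap F=\{0\}$ and $F+L$ belongs to the fan. In particular it contains $\{0\}$.

\medskip
\noindent\hrulefill

\noindent\textbf{Flattening triangulation -- FT}

\noindent\textbf{Input:} a $(k,w)$-triangulation $\Sigma$ of $C$, with $k<d\le w$.

\noindent\textbf{Output:} a $(k+1,w^{10d^5})$-triangulation $\Sigma'$ refining $\Sigma$.

\begin{enumerate}
\item[1:] Triangulate each minimal crowded cone $F$ as in Lemma \ref{reduce}. Let $\Sigma_F$ be the fan of all sums of a cone of this triangulation and a cone of the link of $F$ in $\Sigma$. Mark its rays in $F$ as in Lemma \ref{reduce}(1), and its other rays by primitive vectors.
\item[2:] For each $F$ and each core $E$ in $F$, re-mark $E$ as in Lemma \ref{reduce}(2) and construct $\cP_E$ by Theorem \ref{cayley}.
\item[3:] Let $\cP$ be the set of all cones $G+L$, for all $F$ and $E$, where $G\in\cP_E$ and $L$ is in the link of $E$ in $\Sigma_F$. Mark $G+L$ by the generators of $G$ and of $L$.
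\item[4:] Apply Lemma \ref{glue} to $\cP$ with $H=w^{5d^3}$, and return $\Sigma'$.
\end{enumerate}

\noindent\hrulefill
\medskip

The fans $\Sigma_F$ for different $F$ need not agree along their boundaries. Line 4 repairs these defects together with those from Theorem \ref{cayley}. In Section \ref{BoundsFlat} we check that this line is applicable and that the output is as stated. In Section \ref{BoundsUT} we pass to unimodular triangulations.

\section{Bounds for $(k,w)$-triangulation}\label{BoundsFlat}

We keep the notation of the algorithm. The \emph{open star} of a cone $F$ in a simplicial fan is the union of the relative interiors of the cones containing $F$. It is open in the support of the fan. Its points are uniquely of the form $x+y$ with $x\in\relint F$ and $y$ in a cone of the link, and $x$ depends continuously on the point.

\begin{lemma}\label{applies}
The set $\cP$ satisfies the hypotheses of Lemma \ref{glue} with $H=w^{5d^3}$. Moreover, $U$ meets every $d$-dimensional subcone of a crowded $d$-cone of $\Sigma$.
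\end{lemma}

\begin{proof}
By Lemma \ref{crowded}, the open stars in $\Sigma$ of the minimal crowded cones are pairwise disjoint. Fix one such cone $F$. The open stars in $\Sigma_F$ of its cores are pairwise disjoint as well. A core $E$ lies in no proper face of $F$, because $F$ is minimal. So the open star of $E$ is contained in that of $F$, and is therefore open in $C$.

Let $U_E$ be the set of points $x+y$ in the open star of $E$ with $x\in W_E$. By Theorem \ref{cayley}(1) it is open and dense in this open star, and it is the disjoint union of the relative interiors of the pieces $G+L$ coming from $E$. Thus $U$ is the disjoint union of the open sets $U_E$, which gives hypothesis (2). A crowded $d$-cone containing $F$ is a union of $d$-cones of $\Sigma_F$, and each of these contains a core. Hence $U$ is dense in it, which proves the last assertion.

Every piece lies in a cone of $\Sigma$. By Theorem \ref{cayley}(2) and Lemma \ref{reduce}, its generators have length at most $d\,w^{4d^3+d-1}\le H$. This is hypothesis (1).

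A face of $G+L$ has the form $G'+L'$ with faces $G'$ of $G$ and $L'$ of $L$. If $G'\in\cP_E$, then it is a piece. Otherwise Theorem \ref{cayley}(3) shows that its generators are $\Sigma$-integral and that it misses $U_E$. Since it lies in the closure of $U_E$, it also misses all the other open sets $U_{E'}$. This is hypothesis (3).
\end{proof}

\begin{theorem}\label{round}
The FT algorithm returns a $(k+1,w^{10d^5})$-triangulation of length at most $w^{10d^5}$ over $\Sigma$.
\end{theorem}

\begin{proof}
The length of $\Sigma'$ is at most $H'=H^{2d(d-1)}$, and
$$
H^2H'\le H^{2d^2}=w^{10d^5}.
$$
Note also that $(d!)^2w\le H$. Let $D'$ be a $d$-cone of $\Sigma'$, and let $D$ be the $d$-cone of $\Sigma$ containing it.

If $D$ is not crowded, it is $(k+1,H)$-flat by Lemma \ref{transfer}. By \eqref{inherit}, $D'$ is $(k+1,HH')$-flat.

If $D$ is crowded, then by Lemmas \ref{applies} and \ref{glue} the cone $D'$ lies in a $d$-dimensional piece $G+L$, and its generators have norm at most $H'$ with respect to this piece. The piece lies in $D$. If it comes from $F$ and $E$, then $F$ is a face of $D$ and $\lin G=\lin E$. Let $n$ be a lattice vector with $\|n\|_{G+L}<1/(wH)$. Then $\|n\|_D<1/w$, so $n\in V_D=V_F\subset\lin G$. Consequently
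$$
\|n\|_G=\|n\|_{G+L}<1/r.
$$
By Theorem \ref{cayley}(4), there are no $r$ linearly independent vectors $n$ of this kind. Lemma \ref{transfer} now shows that $G+L$ is $(k+1,(d!)^2wH)$-flat, and hence $(k+1,H^2)$-flat. By \eqref{inherit}, $D'$ is $(k+1,H^2H')$-flat.
\end{proof}

Define
$$
w_k=d^{(10d^5)^k},\qquad k\ge0.
$$

\begin{corollary}\label{boundedmult}
Every triangulation $\Sigma_0$ of $C$ has a simplicial refinement of length at most $w_d^2$ whose $d$-cones have multiplicity at most $w_d^{d+1}$.
\end{corollary}

\begin{proof}
Trivially $\Sigma_0$ is a $(0,w_0)$-triangulation. Running the algorithm $d$ times gives a $(d,w_d)$-triangulation of length at most $w_1\cdots w_d\le w_d^2$ over $\Sigma_0$. Let $D$ be one of its $d$-cones, with generators $v_j$ and forms $u_i$. The determinant of the $u_i$ is a non-zero integer, so
$$
\mu(D)\le\bigl|\det\bigl(u_i(v_j)\bigr)\bigr|\le d!\,w_d^d\le w_d^{d+1}.\qedhere
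$$
\end{proof}

\section{Bounds for unimodular triangulation}\label{BoundsUT}

Once the multiplicities are bounded in terms of $d$, stellar subdivision finishes the job. We need a version of the theorem of \cite{vT19} for a whole fan. With a somewhat larger exponent it has a short direct proof, which follows the scheme of \cite[Theorem 4.1]{BG02}.

\begin{lemma}\label{stellar}
A triangulation $\Sigma$ of $C$ whose $d$-cones have multiplicity at most $\mu$ has a unimodular refinement of length at most $d\mu^{2d}$.
\end{lemma}

\begin{proof}
Let $D$ be a non-unimodular $d$-cone with generators $v_1,\dots,v_d$. Represent the elements of $\Gamma=\ZZ^d/\sum\ZZ v_i$ by vectors $x=\sum x_iv_i$ with $0\le x_i<1$. For each $i$, the coordinate $x_i$ is equidistributed on $\{0,1/m,\dots,(m-1)/m\}$ for some $m$. So the proportion of elements with $x_i>1-1/(2d)$ is less than $1/(2d)$. Hence more than $|\Gamma|/2\ge1$ elements satisfy
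$$
x_i\le1-\frac1{2d}\qquad\text{for all } i.
$$
Choose a non-zero one. We may assume that it is primitive.

Subdivide the whole fan stellarly at $x$, and repeat as long as a non-unimodular $d$-cone is left. The vector $x$ has the same non-zero coordinates in all cones containing it. So whenever a $d$-cone is subdivided, the multiplicity of each new cone is at most $1-1/(2d)$ times the old one, and the sum of the $\Sigma$-lengths of the generators at most doubles. Every cone therefore arises from a cone of $\Sigma$ in at most $2d\log\mu$ steps, where $\log$ is the natural logarithm. The process terminates, and all generators have length at most $d\cdot2^{2d\log\mu}\le d\mu^{2d}$.
\end{proof}

We arrive at the main result.

\begin{theorem}\label{main}
Every $d$-dimensional cone $C\subset\RR^d$, $d\ge2$, has a unimodular triangulation $C=D_1\cup\dots\cup D_t$ such that for all $i$
$$
\Hilb(D_i)\subset c_d\,\Delta_C,\qquad c_d=d^{(10d^5)^{d+1}}.
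$$
\end{theorem}

\begin{proof}
Let $\Sigma_0$ be a triangulation of $C$ without new rays. A vector of $\Sigma_0$-length at most $c$ lies in $c\Delta_C$. By Corollary \ref{boundedmult} and Lemma \ref{stellar}, $\Sigma_0$ has a unimodular refinement of length at most
$$
w_d^2\cdot d\cdot w_d^{2d(d+1)}\le w_d^{2d^2+2d+3}\le w_d^{10d^5}=c_d.
$$
The Hilbert basis of a unimodular cone consists of its primitive generators.
\end{proof}

To pass to polytopes, we apply the Knudsen--Mumford--Waterman theorem to a single simplex that depends only on the dimension.

\begin{corollary}\label{polytopes}
For every $d\geq1$ there is a positive integer $k_d$ such that $k_dP$ has a unimodular triangulation for every lattice $d$-polytope $P\subset\RR^d$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the cone over $P\times\{1\}$ in $\RR^{d+1}$. The generators of the resulting triangulation have last coordinate between $1$ and $c_{d+1}$. Pass to the barycentric subdivision $\Phi$, in which each non-zero cone $D$ contributes the sum $b_D$ of its generators. This fan is again unimodular. Put $N=(d+1)c_{d+1}$, and give $b_D$ the label
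$$
(\dim D,\ \text{last coordinate of } b_D)\in I=\{1,\dots,d+1\}\times\{1,\dots,N\}.
$$
The generators of any one cone of $\Phi$ have distinct labels.

Consider the lattice simplex
$$
\Pi=\Bigl\{x\in\RR_+^I:\sum_{(j,h)\in I}h\,x_{(j,h)}=N!\Bigr\}.
$$
By \cite[Chapter III]{KKMS} there is a positive integer $\nu$ such that $\nu\Pi$ has a triangulation that is unimodular with respect to the lattice points of its affine hull. Fix one. It induces unimodular triangulations of all faces of $\nu\Pi$. The number $k_d=\nu N!$ depends only on $d$.

For a non-zero cone $B\in\Phi$, send the unit vector indexed by the label of each generator to that generator. As $B$ is unimodular, this identifies a coordinate sublattice of $\ZZ^I$ with $\ZZ^{d+1}\cap\lin B$. It maps a face of $\nu\Pi$ onto the slice of $B$ at last coordinate $k_d$. These maps are compatible with passing to faces of $B$. So the transported triangulations of the slices fit together to a unimodular triangulation of $k_dP\times\{k_d\}$.
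\end{proof}

This gives one common factor in each dimension. The stronger statement asked for in \cite[Remark 1.4(b)]{BG02}, that \emph{all} factors beyond a threshold depending only on $d$ work, does not follow from our argument.

\end{document}
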